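\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{con}{Conjecture}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\Eu}{\mathcal N}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

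\begin{document}

\title[The Onsager-type conjecture for planar ideal MHD]{The Onsager-type conjecture for the Els\"asser energies of the two-dimensional ideal MHD equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the flexible part of the Onsager-type conjecture for the Els\"asser energies of ideal magnetohydrodynamics on $\T^2$. For every $\beta<1/3$ there are $C^\beta$ weak solutions that dissipate the total energy and do not conserve the cross helicity. More generally, if $\alpha\le\beta$ and $2\alpha+\beta<1$, we construct solutions $(u,b)\in C^\alpha\times C^\beta$ with constant magnetic energy whose kinetic energy and cross helicity are any Gevrey functions of time obeying the Cauchy--Schwarz inequality with a uniform gap. The condition $2\alpha+\beta<1$ is sharp up to equality. The cross helicity is produced on a Cantor set of magnetic nulls, on which the flux function violates Sard's theorem. The proof combines a self-similar construction of the flux function and of a stress function with a spatially local Newton--Nash iteration.
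\end{abstract}

\maketitle

\noindent\emph{Keywords}: ideal MHD; Onsager-type conjecture; cross helicity; Sard's theorem; convex integration.

\noindent\emph{Mathematics Subject Classification}: 35Q35, 35D30, 76W05.

\section{Introduction}

Ideal magnetohydrodynamics (MHD) models an inviscid, perfectly conducting fluid together with the magnetic field that it carries. Its planar version is a standard model of plasma turbulence. We study the incompressible system
\begin{equation}\label{MHD}
\left\{\begin{aligned}
&\partial_tu+\Div(u\otimes u-b\otimes b)+\nabla P=0,\\
&\partial_tb+\Div(b\otimes u-u\otimes b)=0,\\
&\Div u=\Div b=0
\end{aligned}\right.
\qquad\text{on }\T^2\times\R,\quad \T^2=\R^2/\Z^2.
\end{equation}
Here $u$ is the velocity, $b$ is the magnetic field, $P$ is the total pressure, and $(\Div S)_i=\partial_jS_{ij}$.

\begin{defn}[Weak solution]
A weak solution is a pair $(u,b)$ of continuous vector fields with zero spatial mean that satisfies \eqref{MHD} in the sense of distributions for some $P$.
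\end{defn}

\subsection{Onsager-type conjecture}
Smooth solutions conserve the two Els\"asser energies $\int|u\pm b|^2\dd x$. Equivalently, they conserve the total energy and the cross helicity
\[
\mathcal E(t)=\frac12\int_{\T^2}(|u|^2+|b|^2)\dd x,\qquad \mathcal H_c(t)=\int_{\T^2}u\cdot b\dd x .
\]
For the Euler equations the H\"older threshold for energy conservation is $1/3$. Conservation above it is due to Constantin, E and Titi \cite{CET}. Failure below it was proved by Isett \cite{Ise} in three dimensions and by Giri and Radu \cite{GR} in two, using the method of convex integration developed for fluids by De Lellis and Sz\'ekelyhidi \cite{DS}. Buckmaster and Vicol \cite{BV} predicted the same threshold for MHD. In H\"older spaces their prediction reads as follows.

\begin{con}\label{conj}
\textup{(a)} If $\beta>1/3$, all $C^\beta$ weak solutions conserve $\mathcal E$ and $\mathcal H_c$.
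\textup{(b)} If $\beta<1/3$, some $C^\beta$ weak solution dissipates $\mathcal E$ and has non-constant $\mathcal H_c$.
\end{con}

Part (a) follows in any dimension from the commutator argument of \cite{CET,CKS}. For $(u,b)\in C^\alpha\times C^\beta$ this argument shows more precisely (see \cite[Section 1.1]{GS2}) that
\begin{equation}\label{rigid}
\mathcal H_c\text{ is conserved if }\beta>\tfrac13\text{ and }2\alpha+\beta>1 .
\end{equation}
On $\T^3$, part (b) is known. After the constructions of discontinuous solutions in \cite{BBV,FLS}, Miao, Nie and Ye \cite{MNY} proved it with flows that depend on two variables and whose magnetic field points in the third direction. Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP} found non-conservative H\"older solutions with non-zero magnetic helicity, and Giardi and Sz\'ekelyhidi \cite{GS1,GS2} obtained such solutions for all $\beta<1/3$.

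The planar system is more rigid. The flux function of $b$ is transported by $u$, and the $\Lambda$-convex hull of the system has empty interior \cite{FL,FLS}; see also the discussion in \cite{MNY2}. Moreover, the waves used in \cite{GS2} oscillate in a direction orthogonal to $b$. In the plane such waves generate only stresses parallel to $b\otimes b$. The planar case of Conjecture~\ref{conj}(b) was raised in \cite{MNY}, where energy-dissipating solutions with $b\not\equiv0$ were constructed for $\beta<1/5$. Their magnetic field is Lipschitz, so they conserve $\mathcal H_c$ by \eqref{rigid}. We know of no published planar example with non-constant cross helicity.

\subsection{The main results}
Our first theorem is Conjecture~\ref{conj}(b) on $\T^2$.

\begin{thm}\label{thm1}
For every $0<\beta<1/3$ there is a weak solution $(u,b)\in C^\beta(\T^2\times\R)$ of \eqref{MHD} for which $\mathcal E$, $\mathcal H_c$ and both Els\"asser energies are strictly decreasing.
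\end{thm}

We deduce it from a more precise statement. Let $\G$ be the Gevrey class of smooth functions satisfying $\sup|\partial^\gamma f|\le C^{1+|\gamma|}(|\gamma|!)^2$ for some $C$ and all multi-indices $\gamma$. This class contains cutoff functions, so every real analytic function on a compact interval extends to an element of $\G(\R)$.

\begin{thm}\label{thm2}
Let $0<\alpha\le\beta$ and $2\alpha+\beta<1$. Let $m>0$, and let $e,h\in\G(\R)$ satisfy
\begin{equation}\label{CS}
\inf_{t\in\R}\big(m\,e(t)-h(t)^2\big)>0 .
\end{equation}
Then \eqref{MHD} has a weak solution $u\in C^\alpha(\T^2\times\R)$, $b\in C^\beta(\T^2\times\R)$, with continuous pressure, such that
\begin{equation}\label{profiles}
\int_{\T^2}|u|^2\dd x=e(t),\qquad \int_{\T^2}|b|^2\dd x=m,\qquad \int_{\T^2}u\cdot b\dd x=h(t)
\end{equation}
for all $t$. Its local balance of cross helicity is
\begin{equation}\label{local}
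\partial_t(u\cdot b)+\Div\Big((u\cdot b)u+\big(P-\tfrac12|u|^2-\tfrac12|b|^2\big)b\Big)=h'(t)\,\mu_t,
\end{equation}
where $\mu_t$ is a probability measure on a Cantor set of zero area contained in $\{b(\cdot,t)=0\}$.

Furthermore, there is a family of such solutions that coincide for $t\le0$ and have infinitely many different restrictions to every interval $[0,T]$, $T>0$.
\end{thm}

\begin{rem}
If $\alpha\le\beta$ and $2\alpha+\beta>1$, then \eqref{rigid} applies. Thus in the region $\alpha\le\beta<1$ the threshold for conservation of cross helicity is exactly the line $2\alpha+\beta=1$. In particular $b$ may have any H\"older exponent below $1$. The inequality $h^2\le me$ is necessary for \eqref{profiles}.
\end{rem}

\begin{rem}
Viewed as functions on $\T^d$, our solutions give \eqref{profiles} in every dimension $d\ge2$. Their magnetic field has nulls, and for $d=3$ their magnetic helicity is zero, so Theorem~\ref{thm2} does not contain the results of \cite{GS2}. The construction uses field lines that wind around the torus, and we do not obtain compactly supported solutions on $\R^2$.
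\end{rem}

\subsection{Main ideas}
Every divergence-free field $b$ gives a steady solution $u=b$, the classical Alfv\'enic state. We superpose such a state on an Euler flow. Suppose that $b$ is translated rigidly with velocity $U(t)e_1$, and that $v$ solves the Euler equations and equals $U(t)e_1$ on $\spt b$. Then $(v+b,b)$ solves \eqref{MHD}, and its cross helicity is $\int|b|^2+U(t)\int b_1$. So it suffices to accelerate a flux tube that winds around the torus.

The obstruction is Kelvin's theorem. Inside the tube the pressure must satisfy $\nabla P=-U'e_1$, which is incompatible with periodicity along a regular closed field line. We let the pressure recover on a Cantor set of nulls, like a devil's staircase. The tube is split into $M$ channels, each channel passes through $N$ copies of the whole configuration reduced by a factor $r$, and so on. Each copy carries $1/M$ of the flux and $1/N$ of the pressure jump. To have $b\in C^\beta$ and a stress in $C^{2\alpha}$ we need $M\ge r^{-1-\beta}$ and $N\ge r^{-2\alpha}$. The copies fit into the plane if $MNr^2\ll1$, which is the condition $2\alpha+\beta<1$. The resulting flux function has an interval of critical values, as in Whitney's example \cite{Whi}. The importance of Sard-type properties for planar transport was discovered by Alberti, Bianchini and Crippa \cite{ABC}. The additional difficulty here is that all forces and torques must balance although the stress is a pure pressure on $\spt b$. We arrange this with a self-similar Airy stress function.

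It remains to replace this stress by oscillations of $v$ without changing $v$ on the fractal set $\spt b$. We use the Newton--Nash method of Giri and Radu \cite{GR}, which builds on the temporal oscillations of Cheskidov and Luo \cite{CL}. Its Newton step is non-local. We make it local by switching the waves on and off with travelling cutoffs, so that the Newton source oscillates in space and the Leray projection can be replaced by a compactly supported kernel. Travelling cutoffs were used by Du, Li and Ye \cite{DLY} to prescribe the energy. Spatially local schemes and local inverse divergences appear in \cite{IO,BMNV}. We work with Gevrey bounds, so the iteration needs no mollification step and consists of one scale-invariant step, which we prove in full.

\medskip\noindent\textbf{Organization.} Section~\ref{sec2} reduces both theorems to two propositions, which are proved in Sections~\ref{sec3} and~\ref{sec4}. The appendix contains the rules for Gevrey bounds.

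\section{Proofs of Theorem \ref{thm1} and Theorem \ref{thm2}}\label{sec2}

Theorem~\ref{thm1} follows from Theorem~\ref{thm2} with $\alpha=\beta$, $m=1$, $e=3-\tanh t$ and $h=-\frac14\tanh t$, because $\int|u\pm b|^2=e+m\pm2h$. We now state the two propositions behind Theorem~\ref{thm2}.

\subsection{The flux tube}
The first proposition provides the magnetic field and a stress that accelerates it.

\begin{prop}\label{tube}
Let $\alpha,\beta>0$, $2\alpha+\beta<1$ and $0<\varepsilon<1$. Fix an even $\sigma\in\G(\R)$ with $0\le\sigma\le1$, supported in $(-1-\varepsilon,1+\varepsilon)$ and equal to $1$ on $[-1-\frac\varepsilon2,1+\frac\varepsilon2]$. There exist $r\in(0,1)$, $C\ge1$ and $\Lambda\in4(1+\varepsilon)\mathbb N$, and the following objects on the strip $\{|y_2|\le1+\varepsilon\}$, all $\Lambda$-periodic in $y_1$: a divergence-free field $B\in C^\beta$ supported in $\{|y_2|\le1\}$, a continuous function $\varpi$, and smooth trace-free symmetric tensors $\Theta_k$, $k\ge0$. They have these properties.
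\begin{enumerate}
\item[(a)] With $\av\cdot$ the average over a period cell, $\av{B_1}\ge(1-\varepsilon)\av{|B|^2}^{1/2}>0$.
\item[(b)] For all $k$ and $\gamma$,
\[
|\partial^\gamma\Theta_k|\le C^{1+|\gamma|}(|\gamma|!)^2r^{(2\alpha-|\gamma|)k},\qquad
C^{-1}r^k\le\dist(\cdot,\spt B)\le Cr^k\ \text{ on }\spt\Theta_k .
\]
\item[(c)] $\sigma(y_2)e_1+\nabla\varpi=\Div\sum_k\Theta_k$. Near $y_2=\pm(1+\varepsilon)$ we have $\varpi=0$, $\Theta_k=0$ for $k\ge1$, and $\Theta_0=\pm\Theta_*$ for a constant matrix $\Theta_*$.
\item[(d)] $B_1+\Div(\varpi B)$ is a non-negative measure. In each period it is carried by a Cantor set of zero area on which $B=0$.
\end{enumerate}
\end{prop}

\subsection{The iteration proposition}
Given a smooth field $v$, a length $\ell$ and a time $\tau$, we attach to each point $z=(x,t)$ the Galilean chart
\begin{equation}\label{chart}
\iota_z(x',t')=\big(x+\ell x'+\tau t'v(z),\ t+\tau t'\big),
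\end{equation}
and we put
\[
\|f\|_{v,\ell,\tau}=\sup_z\ \sup_{\gamma}\frac{|\partial^\gamma(f\circ\iota_z)(0)|}{(|\gamma|!)^2}.
\]
Here $\gamma$ ranges over space-time multi-indices. The same supremum over $\gamma\ne0$ is denoted by $[f]_{v,\ell,\tau}$. For functions of $t$ alone we write $\|f\|_\tau$. Finally, let $\Eu(v)=\partial_tv+\Div(v\otimes v)$.

\begin{prop}\label{iter}
Fix integers $n\ge4$ and $\nu\ge3n$, and let $0<c_0\le\frac14$. There is $C_0$ such that the following holds for all sufficiently large integers $K$. Let $\ell^{-1}\ge100$ be an integer, let $\tau>0$, and set
\begin{equation}\label{scales}
\delta=K^{-2n}(\ell/\tau)^2,\quad \ell'=K^{-\nu-1}\ell,\quad\tau'=K^{n-\nu-4}\tau,\quad\delta'=K^{-2n}(\ell'/\tau')^2=K^{6-2n}\delta .
\end{equation}
Let $v$ be a smooth divergence-free field on $\T^2\times\R$. Let $F\subset\T^2\times\R$ be a closed union of complete trajectories of $v$, with time slices $F_t$, and put $d(x,t)=\dist(x,F_t)$. Assume that $\{d(\cdot,t)\ge10\ell\}$ has area at least $c_0$ for all $t$. Let $R$ be a smooth trace-free symmetric tensor supported in $\{d\ge10\ell\}$, let $G=G(t)$ be smooth, and assume
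\begin{equation}\label{hyp}
[v]_{v,\ell,\tau}\le K^{-2}\ell/\tau,\qquad\|R\|_{v,\ell,\tau}\le\delta/K,\qquad G\ge c_0\delta,\qquad\|G\|_\tau\le\delta .
\end{equation}
Then there are a divergence-free field $v'$, a trace-free symmetric tensor $R'$ and a function $\pi$, all smooth, with the following properties.
\begin{enumerate}
\item[(i)] $\Eu(v')-\Eu(v)+\nabla\pi=\Div(R'-R)$.
\item[(ii)] $v'-v$, $R'$ and $\pi$ are supported in $\{d\ge\ell\}$. The field $v'-v$ has zero mean, $|v'-v|\le C_0\delta^{1/2}$ and $|\pi|\le C_0K\delta$.
\item[(iii)] With $G'=G-\int_{\T^2}(|v'|^2-|v|^2)\dd x$,
\[
[v']_{v',\ell',\tau'}\le K^{-2}\ell'/\tau',\qquad\|R'\|_{v',\ell',\tau'}\le\frac{\delta'}{2K},\qquad G'\ge\frac{\delta'}4,\qquad\|G'\|_{\tau'}\le\delta' .
\]
\item[(iv)] For every $t_*$, the restriction of $(v',R',\pi)$ to $t\le t_*$ depends only on the parameters, on $F$, and on the restriction of $(v,R,G)$ to $t\le t_*+5\tau$. There is also a second triple satisfying \textup{(i)--(iii)} that agrees with the first for $t\le t_*$, and whose velocity differs from $v'$ by at least $\delta^{1/2}/C_0$ at some point with $t\le t_*+2\tau$.
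\end{enumerate}
\end{prop}

In this proposition and its proof a prime denotes the next stage, not a derivative. Note that no equation is imposed on $(v,R)$.

\subsection{Propositions \ref{tube} and \ref{iter} imply Theorem \ref{thm2}}
We have $\alpha<1/3$. After increasing $\alpha$ and $\beta$ slightly, we may assume that $\alpha$ is rational. Multiplying its numerator and denominator by a large integer, we write
\begin{equation}\label{alpha}
\alpha=\frac{n-3}{\nu+1},\qquad n\ge4,\quad\nu\ge3n .
\end{equation}
The remaining parameters are chosen in the order $\varepsilon$, $K$, $s$, $\ell_0$.

\step{Step 1: The subsolution.}
Since $e-2h+m-(h-m)^2/m=e-h^2/m$, condition \eqref{CS} allows us to fix $\varepsilon$ so that
\begin{equation}\label{eps}
\inf_t\Big(e-2h+m-\frac{(h-m)^2}{(1-\varepsilon)^2m}\Big)>0 .
\end{equation}
Apply Proposition~\ref{tube} and define
\[
b_*=\Big(\frac{m}{\av{|B|^2}}\Big)^{1/2},\qquad U(t)=\frac{h(t)-m}{b_*\av{B_1}},\qquad X(t)=\int_0^tU .
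\]
Let $s>0$ be such that $(s\Lambda)^{-1}$ is an integer. Then $\T^2$ is divided into an even number of bands $\{|x_2/s-2j(1+\varepsilon)|\le1+\varepsilon\}$. In the $j$th band we put
\[
y=s^{-1}\big(x-(-1)^jX(t)e_1\big)-2j(1+\varepsilon)e_2
\]
and
\begin{equation}\label{sub}
\begin{aligned}
b&=(-1)^jb_*B(y), &\qquad \bar v&=(-1)^jU(t)\sigma(y_2)e_1,\\
\bar p&=(-1)^js\,U'(t)\varpi(y), & S_k&=(-1)^js\,U'(t)\Theta_k(y).
\end{aligned}
\end{equation}
By Proposition~\ref{tube}(c), these expressions match near the common boundary of two adjacent bands. Since $\Div(\bar v\otimes\bar v)=0$, they satisfy
\begin{equation}\label{ER0}
\Eu(\bar v)+\nabla\bar p=\Div\sum_{k\ge0}S_k .
\end{equation}
The fields $\bar v$ and $b$ are divergence free with zero mean, $b\in C^\beta(\T^2\times\R)$, and
\begin{equation}\label{ints}
\int|b|^2\dd x=m,\qquad\int\bar v\cdot b\dd x=h-m .
\end{equation}
The function
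\[
G_0=e-2h+m-\int|\bar v|^2\dd x=e-2h+m-\av{\sigma^2}U^2
\]
belongs to $\G$ and does not depend on $s$. By \eqref{eps} and Proposition~\ref{tube}(a), $\inf G_0>0$. We set $\delta_0=\sup G_0$ and $c_0=\min\{\varepsilon/4,\ \inf G_0/\delta_0\}$.

Let $F=\spt b$, and define $d$ as in Proposition~\ref{iter}. The set $F$ is a union of trajectories of any smooth field that equals $\bar v$ on $F$. The layers $\{|y_2|\ge1+\varepsilon/2\}$ have total area at least $c_0$, and $d\ge s\varepsilon/2$ on them.

\step{Step 2: Estimates for $S_k$.}
Put $r_k=sr^k\le1$. We claim that there is $C_1$, independent of $s$ and $k$, with the following properties. First, $d\ge r_k/C_1$ on $\spt S_k$. Second, if $v$ is smooth and $v=\bar v$ on $F$, then
\begin{equation}\label{Sk}
\epsilon:=\frac{\ell}{r_k}+\tau\|\nabla v\|_{L^\infty}+\frac{\tau}{r_k^{1/2}}\le\frac1{C_1}
\quad\Longrightarrow\quad\|S_k\|_{v,\ell,\tau}\le C_1s\,r^{2\alpha k}.
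\end{equation}
The first property follows from Proposition~\ref{tube}(b). For the second, let $z=(x,t)\in\spt S_k$ lie in the $j$th band. This band contains a point of $F_t$ within distance $Cr_k$ of $x$, so
\[
|v(z)-(-1)^jU(t)e_1|\le Cr_k\|\nabla v\|_{L^\infty}.
\]
Up to the factor $\pm s$ and a translation, $S_k\circ\iota_z$ is the composition of $(\xi,t)\mapsto U'(t)\Theta_k(r^k\xi)$ with
\[
(x',t')\mapsto\Big(r_k^{-1}\big(x+\ell x'+\tau t'v(z)-(-1)^jX(t+\tau t')e_1\big),\ t+\tau t'\Big).
\]
The outer function is of type $(Cr^{2\alpha k},C)$ in the sense of the appendix. The derivatives of order $i\ge1$ of the inner map at $0$ are bounded by $(C\epsilon)^i(i!)^2$; for $i\ge2$ we use $\tau^i/r_k\le(\tau r_k^{-1/2})^i$. Lemma~\ref{gev}(iii) now gives \eqref{Sk}.

\step{Step 3: The iteration.}
Fix $K$ large in terms of $n,\nu,c_0$ and $C_1$. Then fix $s$ so small that
\begin{equation}\label{s}
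C_1s\,(1-r^{2\alpha})^{-1}\le\delta_0/(2K).
\end{equation}
For a large integer $\ell_0^{-1}$, put
\[
\ell_q=K^{-(\nu+1)q}\ell_0,\qquad\delta_q=\delta_0(\ell_q/\ell_0)^{2\alpha},\qquad\tau_q=K^{-n}\ell_q\delta_q^{-1/2}=\tau_0(\ell_q/\ell_0)^{1-\alpha}.
\]
By \eqref{alpha}, consecutive triples are related by \eqref{scales}. Let $\bar S_q$ be the sum of the finitely many $S_k$ with $\ell_{q+1}/\ell_0<r^k\le\ell_q/\ell_0$. For these $k$,
\[
\ell_q/r_k\le K^{\nu+1}\ell_0/s,\qquad\tau_qr_k^{-1/2}\le\tau_0(K^{\nu+1}/s)^{1/2}.
\]
Both bounds tend to $0$ with $\ell_0$. Hence, for small $\ell_0$ and all $q$, Step 2 and \eqref{s} give
\begin{equation}\label{inject}
\spt\bar S_q\subset\{d\ge10\ell_q\},\qquad\|\bar S_q\|_{v,\ell_q,\tau_q}\le\frac{\delta_q}{2K},
\end{equation}
whenever $v=\bar v$ on $F$ and $[v]_{v,\ell_q,\tau_q}\le K^{-2}\ell_q/\tau_q$. The ratio $\ell_0/\tau_0$ does not depend on $\ell_0$. So for small $\ell_0$ we also have
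\[
[\bar v]_{\bar v,\ell_0,\tau_0}\le K^{-2}\ell_0/\tau_0,\qquad\|G_0\|_{\tau_0}\le\delta_0,\qquad10\ell_0\le s\varepsilon/2 .
\]
Thus $(v_0,R_0,G_0)=(\bar v,\bar S_0,G_0)$ satisfies the hypotheses of Proposition~\ref{iter} at the scales $(\ell_0,\tau_0)$. Put $p_0=\bar p$. Having reached stage $q$, apply the proposition and set
\[
v_{q+1}=v',\qquad R_{q+1}=R'+\bar S_{q+1},\qquad G_{q+1}=G',\qquad p_{q+1}=p_q+\pi .
\]
By (ii), (iii) and \eqref{inject}, the hypotheses hold at stage $q+1$. By (i) and \eqref{ER0},
\[
\Eu(v_q)+\nabla p_q=\Div\Big(R_q+\sum_{i>q}\bar S_i\Big),\qquad\int|v_q|^2\dd x=e-2h+m-G_q .
\]
By (ii), $(v_q,p_q)$ converges uniformly. The stress and $G_q$ tend uniformly to zero. The limit $(v,p)$ therefore satisfies
\begin{equation}\label{euler}
\Eu(v)+\nabla p=0,\quad\Div v=0,\quad(v,p)=(\bar v,\bar p)\text{ on }F,\quad\int|v|^2\dd x=e-2h+m,
\end{equation}
and $v$ has zero mean. The $v_q$ are uniformly bounded, so (ii) and \eqref{hyp} give
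\[
|v_{q+1}-v_q|\le C\ell_q^\alpha,\qquad|\nabla_{x,t}(v_{q+1}-v_q)|\le C\ell_q^{\alpha-1},
\]
with $C$ independent of $q$. Since $\ell_q$ is a geometric sequence, $v\in C^\alpha(\T^2\times\R)$.

\step{Step 4: The MHD solution.}
Set $u=v+b\in C^\alpha$ and $P=p$. In the $j$th band let $V=(-1)^jU(t)e_1$. There $v=V$ wherever $b\ne0$, and $\partial_tb+V\cdot\nabla b=0$. Consequently
\[
\Div(v\otimes b)=V\Div b=0,\qquad\Div(b\otimes v)=V\cdot\nabla b=-\partial_tb .
\]
We also have
\[
u\otimes u-b\otimes b=v\otimes v+v\otimes b+b\otimes v,\qquad b\otimes u-u\otimes b=b\otimes v-v\otimes b .
\]
Together with \eqref{euler}, these identities give \eqref{MHD}. The relations \eqref{profiles} follow from \eqref{ints} and \eqref{euler}.

In the $j$th band, $u\cdot b=V\cdot b+|b|^2$, and the flux in \eqref{local} equals $(u\cdot b)V+(\bar p-\frac12|V|^2)b$. The left side of \eqref{local} is therefore
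\[
V'\cdot b+\Div(\bar p\,b)=b_*U'(t)\big(B_1+\Div(\varpi B)\big)(y)=h'(t)\,\frac{(B_1+\Div(\varpi B))(y)}{\av{B_1}} .
\]
By Proposition~\ref{tube}(d), the last quotient defines a probability measure $\mu_t$ with the stated support.

\step{Step 5: Non-uniqueness.}
Fix $q$ and let $t_*=5\sum_{i>q}\tau_i$. At stage $q$ use the second triple in (iv), and then continue as before. The limit $v^{(q)}$ has all the properties of $v$, and $v^{(q)}=v$ for $t\le0$ by the first part of (iv). At some point with $t\le t_*+2\tau_q$,
\[
|v^{(q)}-v|\ge\delta_q^{1/2}/C_0-2C_0\sum_{i>q}\delta_i^{1/2}>0,
\]
because $K$ is large. As $q\to\infty$, we have $t_*+2\tau_q\to0$ and $v^{(q)}\to v$ uniformly. Hence the solutions $(v^{(q)}+b,b)$ have infinitely many different restrictions to each $[0,T]$. This proves Theorem~\ref{thm2}.\qed

\section{Proof of Proposition \ref{tube}}\label{sec3}

In this section points of the plane are denoted by $x$. Let $Q=[-1,1]^2$ and
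\[
\D A=\nabla^2A-\tfrac12\Delta A\,\Id .
\]
The operator $\D$ annihilates constants and the functions $|x-x_0|^2$, and $\Div\D A=\frac12\nabla\Delta A$. Fix $\zeta\in\G(\R)$ with $\zeta=0$ on $(-\infty,-\frac14]$ and $\zeta=1$ on $[\frac14,\infty)$.

\step{Step 1: A balanced set of points.}
For small $r>0$ let
\[
M=\lceil r^{-1-\beta}\rceil,\qquad N=4\lceil r^{-2\alpha}\rceil,\qquad c=\frac1{32(1-r^2)} .
\]
Since $2\alpha+\beta<1$, we have $MNr^2\to0$ as $r\to0$.

Let $\Omega$ be the closed disc with centre $(\frac1{10},0)$ and radius $\frac1{100}$. The map $z\mapsto z^*=(\frac1{16}-|z|^2)^{1/2}z/|z|$ is bi-Lipschitz on $\Omega$. The four sets $\pm\Omega$, $\pm\Omega^*$ are disjoint compact subsets of $(-\frac14,\frac14)^2$. Hence, for small $r$, we can choose $MN/4$ points $z\in\Omega$ so that the $MN$ points $\pm z,\pm z^*$ are at distance at least $10r$ from one another and from the boundary of $\frac14Q$. Fix such an $r$, with $MNr^2<1$.

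Label these points $x_{ij}$, $1\le i\le M$, $1\le j\le N$, so that each value of $i$ receives $N/4$ complete quadruples $\{\pm z,\pm z^*\}$. Each quadruple has mean $0$ and mean square norm $\frac1{32}$. Therefore
\begin{equation}\label{balance}
\frac1N\sum_{j=1}^N\big(|x-x_{ij}|^2+cr^2\big)=|x|^2+c\qquad\text{for all }x\text{ and }i .
\end{equation}
This identity expresses the balance of forces and torques. Put $f_{ij}(x)=x_{ij}+rx$.

\step{Step 2: The generator.}
Define
\[
\psi_0(x)=\zeta(x_2),\qquad A_0(x)=\tfrac12\zeta(x_1)(|x|^2+c).
\]

\begin{lem}\label{gen}
There are a smooth function $\psi_1$ and a locally Gevrey function $A_1$ on $\R^2$ such that
\begin{enumerate}
\item[(1)] $\psi_1-\psi_0$ and $A_1-A_0$ are supported in $\frac12Q$;
\item[(2)] near $f_{ij}(Q)$ we have $\psi_1=M^{-1}(i-1+\psi_0\circ f_{ij}^{-1})$ and $\D A_1=N^{-1}(\D A_0)\circ f_{ij}^{-1}$;
\item[(3)] $\spt\nabla\psi_1\cap\spt\D A_1\subset\bigcup_{i,j}f_{ij}(\frac14Q)$.
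\end{enumerate}
\end{lem}

\begin{proof}
Choose $a_1<\dots<a_N$ and $b_1<\dots<b_M$ in $(-\frac14,\frac14)$. Choose $\bar r>0$ so small that the squares $(a_j,b_i)+2\bar rQ$ are disjoint and lie in $(-\frac14,\frac14)^2$. There is a smooth diffeomorphism $Y=(Y_1,Y_2)$ of $\R^2$, equal to the identity outside a compact subset of $(-\frac14,\frac14)^2$, such that
\begin{equation}\label{Y}
Y(f_{ij}(x))=(a_j,b_i)+\bar rx\qquad(x\in2Q).
\end{equation}
Indeed, using compactly supported flows, one shrinks the squares $f_{ij}(2Q)$ homothetically, translates the small squares one at a time along paths that avoid the others, and expands them again.

Take a smooth function $\kappa$, supported in $[-\frac12,\frac12]$ and equal to $1$ on $[-\frac13,\frac13]$, and put
\[
\psi_1=(1-\kappa(Y_1))\,\zeta(Y_2)+\frac{\kappa(Y_1)}M\sum_{i=1}^M\zeta\Big(\frac{Y_2-b_i}{\bar r}\Big).
\]
On the disjoint open channels $O_i=\{|Y_2-b_i|<2\bar r\}$ put
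\[
A^{(i)}=\frac1{2N}\sum_{j=1}^N\zeta\Big(\frac{Y_1-a_j}{\bar r}\Big)\big(|x-x_{ij}|^2+cr^2\big).
\]
In $O_i$, the $j$th cutoff factor is locally constant outside $\{|Y_1-a_j|\le\bar r/4\}$, and $Y$ is affine near this set by \eqref{Y}. So $A^{(i)}$ is locally Gevrey in $O_i$. By \eqref{balance}, $A^{(i)}=A_0$ where $|Y_1|\ge\frac14$. Choose $\kappa_i\in\G$, compactly supported in $O_i$ and equal to $1$ near $\{|Y_1|\le\frac14,\ |Y_2-b_i|\le\bar r\}$, and set
\[
A_1=A_0+\sum_i\kappa_i(A^{(i)}-A_0).
\]
Then (1) holds, and $A_1=A^{(i)}$ near $\{|Y_2-b_i|\le\bar r\}$. Near $f_{ij}(Q)$, the $j$th term of $A^{(i)}$ equals $N^{-1}r^2A_0\circ f_{ij}^{-1}$, and $\D$ annihilates the other terms. Together with \eqref{Y}, this gives (2).

To prove (3), let $x$ belong to both supports. On $\{|Y_1|>\frac14\}$ we have $\D A_1=\D A_0=0$, so $|Y_1(x)|\le\frac14$. Since $x\in\spt\nabla\psi_1$, it follows that $|Y_2(x)-b_i|\le\bar r/4$ for some $i$. Then $x\in\spt\D A^{(i)}$, so $|Y_1(x)-a_j|\le\bar r/4$ for some $j$. By \eqref{Y}, $x\in f_{ij}(\frac14Q)$.
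\end{proof}

\step{Step 3: The self-similar limit.}
For a word $w$ in the letters $(i,j)$, including the empty word, let $|w|$ be its length and $f_w$ the corresponding composition of the maps $f_{ij}$. Define
\[
\psi=\psi_0+\sum_wM^{-|w|}(\psi_1-\psi_0)\circ f_w^{-1},\qquad
A=A_0+\sum_w\Big(\frac{r^2}N\Big)^{|w|}(A_1-A_0)\circ f_w^{-1}.
\]
Let $\psi_k,A_k$ be the partial sums over $|w|<k$. The terms with $|w|=k$ have disjoint supports, so
\[
|\nabla(\psi_{k+1}-\psi_k)|+r^k|\nabla^2(\psi_{k+1}-\psi_k)|\le Cr^{\beta k},\qquad|\nabla^2(A_{k+1}-A_k)|\le Cr^{2\alpha k}.
\]
Hence $\nabla\psi\in C^\beta$ and $A\in C^2$. Outside $\frac12Q$ we have $(\psi,A)=(\psi_0,A_0)$, and outside $\bigcup f_{ij}(\frac12Q)$ we have $(\psi,A)=(\psi_1,A_1)$. By Lemma~\ref{gen}(2) and induction,
\begin{equation}\label{selfsim}
\nabla\psi=(Mr)^{-|w|}(\nabla\psi)\circ f_w^{-1},\qquad\D A=N^{-|w|}(\D A)\circ f_w^{-1}\qquad\text{near }f_w(Q).
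\end{equation}
In particular $\nabla\psi=0$ on the Cantor set $\mathcal C=\bigcap_k\bigcup_{|w|=k}f_w(Q)$, which has zero area. The point of $\mathcal C$ with address $(i_l,j_l)_{l\ge1}$ has $\psi=\sum_l(i_l-1)M^{-l}$, so every number in $[0,1]$ is a critical value of $\psi$.

Let $\omega\in\G$ be supported in $\frac78Q$ and equal to $1$ on $\frac34Q$. Put
\[
H=\Big(\omega-\sum_{i,j}\omega\circ f_{ij}^{-1}\Big)\D A .
\]
Near $\spt H$ we have $(\psi,A)=(\psi_1,A_1)$. Thus $H\in\G$, and by Lemma~\ref{gen}(3) the compact set $\spt H\subset\frac78Q$ is disjoint from $\spt\nabla\psi$. Telescoping with \eqref{selfsim} gives
\begin{equation}\label{tele}
\omega\,\D A=\sum_{k\ge0}H_k,\qquad H_k=N^{-k}\sum_{|w|=k}H\circ f_w^{-1}.
\end{equation}
By \eqref{selfsim} again, $\spt\nabla\psi\cap f_w(Q)=f_w(\spt\nabla\psi\cap Q)$. Therefore
\begin{equation}\label{distH}
C^{-1}r^k\le\dist(\cdot,\spt\nabla\psi)\le Cr^k\qquad\text{on }\spt H_k .
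\end{equation}

Write $B^\psi=(\partial_2\psi,-\partial_1\psi)$. By Lemma~\ref{gen} and induction, the supports of $\nabla\psi_k$ and $\D A_k$ meet only inside the squares $f_w(Q)$ with $|w|=k$. There they are rescaled copies of $\nabla\psi_0$ and $\D A_0$, with the factors in \eqref{selfsim}. Hence
\[
\Div\big(\tfrac12\Delta A_k\,B^{\psi_k}\big)=B^{\psi_k}\cdot\Div\D A_k=(MN)^{-k}\sum_{|w|=k}r^{-2k}\phi\circ f_w^{-1},
\]
where $\phi=\frac12\zeta'(x_2)\partial_1\Delta A_0$ is supported in $\frac14Q$ and has integral $1$. Letting $k\to\infty$, we obtain
\begin{equation}\label{mu}
\Div\big(\tfrac12\Delta A\,B^\psi\big)=\mu,
\end{equation}
where $\mu$ is the probability measure on $\mathcal C$ that gives mass $(MN)^{-|w|}$ to $f_w(Q)$.

\step{Step 4: Periodization.}
Let $\Lambda\in4(1+\varepsilon)\mathbb N$ be large. We first widen the tube away from $Q$. Choose a smooth $\zeta_\varepsilon$ with $\zeta_\varepsilon=0$ on $(-\infty,-1]$, $\zeta_\varepsilon=1$ on $[1,\infty)$ and $0\le\zeta_\varepsilon'\le\frac{1+\varepsilon}2$. Choose a smooth $\tilde\kappa$ that vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. For $|x_1|\le\Lambda/2$ let
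\[
B=B^{\tilde\psi},\qquad\tilde\psi=\psi+\tilde\kappa(x_1)(\zeta_\varepsilon-\zeta)(x_2).
\]
Since $B=\zeta_\varepsilon'(x_2)e_1$ for $|x_1|\ge2$, it extends to a periodic divergence-free $C^\beta$ field supported in $\{|x_2|\le1\}$. Moreover
\[
\av{B_1}=\frac1{2(1+\varepsilon)},\qquad\av{|B|^2}\le\frac14+\frac C\Lambda,
\]
with $C$ independent of $\Lambda$. This gives (a) for large $\Lambda$, which we now fix.

Let $\mathsf q(x)=\frac16x_1^3+\frac12x_1x_2^2$ and $c_*=\frac c2-\frac{\Lambda^2}{24}$. For $|x_1|\le\Lambda/2$ put
\[
\Phi(x)=\mathsf q(x+\tfrac\Lambda2e_1)-\Lambda A(x)+c_*x_1 .
\]
For $x_1\le-1$ we have $\Phi=\mathsf q(x+\frac\Lambda2e_1)+c_*x_1$. For $x_1\ge1$, the identity
\[
\mathsf q(x+\tfrac\Lambda2e_1)-\mathsf q(x-\tfrac\Lambda2e_1)=\tfrac\Lambda2|x|^2+\tfrac{\Lambda^3}{24}
\]
gives $\Phi=\mathsf q(x-\frac\Lambda2e_1)+c_*(x_1-\Lambda)$. This is the same polynomial translated by $\Lambda e_1$. So the periodic extension of $\Phi$ is polynomial near $x_1=\pm\Lambda/2$.

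With $\nabla^\perp=(-\partial_2,\partial_1)$ and $\mathsf E=e_1\otimes e_2+e_2\otimes e_1$, define
\[
\mathsf T=\Big(\int_0^{x_2}\sigma\Big)\mathsf E+\nabla^\perp\otimes\nabla^\perp\big(\sigma(x_2)\Phi\big),\qquad\varpi=-\tfrac12\tr\mathsf T,\qquad\Theta=\mathsf T+\varpi\,\Id .
\]
Then $\Div\mathsf T=\sigma e_1$, that is, $\sigma e_1+\nabla\varpi=\Div\Theta$. Near $x_2=\pm(1+\varepsilon)$ we have $\varpi=0$ and $\Theta=\pm(\int_0^\infty\sigma)\mathsf E$. Since $\nabla^\perp\otimes\nabla^\perp\mathsf q=x_1\Id-x_2\mathsf E$ and $\nabla^\perp\otimes\nabla^\perp A=\frac12\Delta A\,\Id-\D A$, we find
\begin{equation}\label{inner}
\varpi=-x_1-\tfrac\Lambda2+\tfrac\Lambda2\Delta A,\qquad\Theta=\Lambda\,\D A\qquad\text{for }|x_1|\le\tfrac\Lambda2,\ |x_2|\le1+\tfrac\varepsilon2 .
\end{equation}
Set $\Theta_0=(1-\omega)\Theta+\Lambda H_0$ and $\Theta_k=\Lambda H_k$ for $k\ge1$, extended periodically. By \eqref{tele}, $\sum_k\Theta_k=\Theta$, which proves (c).

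The tensor $(1-\omega)\Theta$ is Gevrey. By \eqref{inner}, its support in one period lies in
\[
\{|x_2|\ge1+\tfrac\varepsilon2\}\cup\{|x_1|\le\tfrac14,\ |x_2|\ge\tfrac34\},
\]
and this set is disjoint from $\spt B$. Since $B=B^\psi$ in $Q$ and $N^{-1}\le r^{2\alpha}$, property (b) follows from \eqref{tele} and \eqref{distH}. Finally, \eqref{mu} and \eqref{inner} give $B_1+\Div(\varpi B)=\Lambda\mu$ in each period, which is (d).\qed

\section{Proof of Proposition \ref{iter}}\label{sec4}

In this section constants, including those implicit in $\lesssim$, depend only on $n$, $\nu$ and $c_0$. We take $K$ large in terms of them. Fix $\vartheta\in\G(\R)$ with $0\le\vartheta\le1$, supported in $(-1,1)$ and equal to $1$ on $[-\frac34,\frac34]$.

\step{Step 1: Normalization.}
After rescaling space and time we may assume $\ell=\tau=1$. The torus then has integer side at least $100$, and integrals over $\T^2$ become spatial averages $\av\cdot$. Put
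\[
a=K^{-n},\qquad\lambda=K^\nu\ge a^{-3},
\]
so that
\[
\delta=a^2,\qquad\delta'=K^6a^4,\qquad\ell'=(K\lambda)^{-1},\qquad\tau'=(K^4a\lambda)^{-1}.
\]
We use the charts \eqref{chart} of $v$ with three pairs of scales:
\[
(\ell_0,\tau_0)=(1,1),\qquad(\ell_1,\tau_1)=(K^{-1},K^{-2}),\qquad(\ell_2,\tau_2)=(\lambda^{-1},(a\lambda)^{-1}).
\]
These symbols are local to this section. We write $f=O_i(A)$ on a set if, for each $z$ in the set, $f\circ\iota_z$ is of type $(CA,C)$ at $0$ when the chart has scales $(\ell_i,\tau_i)$. The following rules will each be used a number of times that does not depend on $K$.

\begin{enumerate}
\item[(R1)] $O_0(A)\subset O_1(A)\subset O_2(A)$ and $O_i(A)O_i(\tilde A)\subset O_i(A\tilde A)$. A spatial derivative costs a factor $\ell_i^{-1}$. A fixed analytic function of $O_i(1)$ quantities, with values in a fixed compact subset of its domain, is $O_i(1)$.
\item[(R2)] In the definition of $O_i$, one may replace $v(z)$ by any $V$ with $|V-v(z)|\lesssim\ell_i/\tau_i$. For such a constant $V$, the derivative $\partial_t+V\cdot\nabla$ costs a factor $\tau_i^{-1}$.
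\item[(R3)] Spatial convolution with a kernel $\mathsf k\in L^1$ supported in $\{|x|\le a\}$ maps $O_2(A)$ to $O_2(A\|\mathsf k\|_{L^1})$.
\item[(R4)] If $f=O_i(A)$ everywhere, then $\av f=O_i(A)$.
\end{enumerate}

Rules (R1) and (R2) follow from Lemma~\ref{gev}, since the change of velocity is a bounded linear change of the chart variables. Rule (R3) follows from (R2), because $|\nabla v|\lesssim1$ and $\ell_2/\tau_2=a$.

For (R4), fix $t_0$. For each lattice point $x_p\in\ell_i\Z^2$ of the torus let $V_p=v(x_p,t_0)$, and consider the bump $(\vartheta\otimes\vartheta)\big((x-x_p-(t-t_0)V_p)/\ell_i\big)$. Dividing these bumps by their sum gives a partition of unity $\{\zeta_p\}$ for $t$ near $t_0$. At time $t_0$ we have $|v-V_p|\lesssim\ell_i\le\ell_i/\tau_i$ on $\spt\zeta_p$, so $\zeta_p=O_i(1)$ at that time. Now use (R2), the bounded overlap of the supports, and
\[
\frac{\mathrm d^j}{\mathrm dt^j}\int f\dd x=\sum_p\int(\partial_t+V_p\cdot\nabla)^j(\zeta_pf)\dd x .
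\]

\step{Step 2: Moving cells.}
Let $I=(x_I,t_I)$ range over the integer points of space-time. Put
\[
V_I=v(x_I,t_I),\quad v_I=v-V_I,\quad D_I=\partial_t+V_I\cdot\nabla,\quad y=x-x_I-(t-t_I)V_I,
\]
and let $Q_I(\varrho)=\{|y|_\infty\le\varrho,\ |t-t_I|\le1\}$. In the coordinates $(y,t)$, the operator $D_I$ is $\partial_t$. By \eqref{hyp}, $|\nabla v|\lesssim K^{-2}$ and $|D_Iv|\lesssim K^{-2}(1+|v_I|)$. Gr\"onwall's inequality and \eqref{hyp} then give
\begin{equation}\label{vI}
v_I=O_0(K^{-2})\quad\text{on }Q_I(5).
\end{equation}
By (R2), the classes $O_0$ and $O_1$ on $Q_I(5)$ can be computed in the coordinates $(y,t)$.

If $Q_I(3)$ meets $Q_{\tilde I}(3)$, then $|V_I-V_{\tilde I}|\lesssim K^{-2}$ by \eqref{vI}. It follows that each $Q_I(3)$ meets a bounded number of the others. For an integer $j$ and $|t-j|\le\frac12$, the map $x\mapsto x+(t-j)v(x,j)$ differs from the identity by a map with Lipschitz constant $\lesssim K^{-2}$, so it is onto. Taking a lattice point nearest to the preimage, we see that every $(x,t)$ satisfies $|y|_\infty\le\frac34$ and $|t-t_I|\le\frac12$ for some $I$. Hence
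\[
\chi_I=\vartheta_I\Big(\sum_{\tilde I}\vartheta_{\tilde I}^2\Big)^{-1/2},\qquad\vartheta_I=\vartheta(y_1)\vartheta(y_2)\vartheta(t-t_I),
\]
satisfy $\chi_I=O_0(1)$ and $\sum_I\chi_I^2=1$.

Call $I$ \emph{active} if $Q_I(1)$ meets $\{d\ge10\}$. For active $I$,
\begin{equation}\label{away}
Q_I(3)\subset\{d\ge1\}.
\end{equation}
Otherwise a trajectory contained in $F$ would meet $Q_I(4)$. By \eqref{vI} it would stay in $Q_I(5)$ for $|t-t_I|\le1$, and then $d\le6\sqrt2<10$ on $Q_I(1)$.

Let $\chi=\sum_{I\text{ active}}\chi_I^2$. Then $\chi=1$ on $\{d\ge10\}\supset\spt R$, and $c_0\le\av\chi\le1$. By (R1), (R4) and \eqref{hyp},
\begin{equation}\label{rho}
\rho(t):=\frac{G(t)-\delta'/2}{2\av\chi(t)}\qquad\text{satisfies}\qquad\rho=O_0(a^2),\quad\rho\ge\frac{c_0a^2}4 .
\end{equation}

\step{Step 3: Amplitudes and travelling cutoffs.}
Let $\xi_1,\xi_2,\xi_3$ be unit vectors at angles $0,\frac\pi3,\frac{2\pi}3$. The matrices $\xi_i^\perp\otimes\xi_i^\perp$ form a basis of the symmetric matrices, and their sum is $\frac32\Id$. Waves are indexed by $J=(I,i)$, $i=1,2,3$.

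For a vector field $Z$ on $Q_I(5)$, define in the coordinates $(y,t)$
\[
\mathcal T_Zf(y,t)=-\int_{t_I}^t(Z\cdot\nabla f)(y,\bar t)\dd\bar t .
\]
We put
\begin{equation}\label{phase}
\varphi_J=\sum_{j=0}^\nu\mathcal T_{v_I}^j(\xi_i\cdot y),\qquad\mathsf n_J=\nabla^\perp\varphi_J=\xi_i^\perp+O_0(K^{-2}),
\end{equation}
where the estimate follows from \eqref{vI}. Since $R/\rho=O_0(K^{-1})$, the linear system
\[
\sum_{i=1}^3\Gamma_{I,i}\,\mathsf n_{I,i}\otimes\mathsf n_{I,i}=\Id-R/\rho
\]
has a unique solution on $Q_I(5)$, with $\Gamma_{I,i}=O_0(1)$ and $\Gamma_{I,i}\ge\frac12$. For active $I$ put $A_J=\chi_I(\rho\,\Gamma_J)^{1/2}$. From now on, sums over $J$ run over active cells. We have
\begin{equation}\label{amp}
A_J=O_0(a),\qquad\sum_JA_J^2\,\mathsf n_J\otimes\mathsf n_J=\rho\chi\,\Id-R .
\end{equation}

Two different indices $J,\tilde J$, active or not, are \emph{neighbours} if $Q_I(1)$ meets $Q_{\tilde I}(1)$. Let $N_0$ be an absolute bound for the number of neighbours, and let $\kappa=1/(10N_0)$. Fix a $1$-periodic $g\in\G(\R)$, supported within distance $\kappa$ of $\Z$, with $\int_0^1g^2=1$. Put
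\[
\theta_J=Ky_1+K^2t+s_J,\qquad g_J=g(\theta_J).
\]
We choose the shifts $s_J\in[0,1)$ so that $\dist(\theta_J-\theta_{\tilde J},\Z)\ge3\kappa$ on the overlap of any two neighbours. On such an overlap, $\theta_J-\theta_{\tilde J}$ is an affine function of $t$ alone, with slope at most $K|V_I-V_{\tilde I}|\lesssim K^{-1}$. A neighbour whose shift is already chosen thus excludes a set of values of $s_J$ of measure at most $7\kappa$. Since $7\kappa N_0<1$, the shifts can be chosen one after another. To be definite, we treat all even $t_I$ first and then all odd $t_I$, use a fixed order within each time level, and take the smallest admissible shift. Here it is enough to compare indices with $|t_I-t_{\tilde I}|\le1$, because the supports of the other $\chi_I$ are disjoint in time. As a result,
\begin{equation}\label{disj}
\text{the functions }A_Jg_J\text{ have pairwise disjoint supports.}
\end{equation}

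\step{Step 4: The Newton perturbation.}
For divergence-free fields $Z$ and $w$, let
\[
L_Zw=\partial_tw+Z\cdot\nabla w+w\cdot\nabla Z=D_Iw+\Div\big((Z-V_I)\otimes w+w\otimes(Z-V_I)\big).
\]
Fix a smooth radial function $\eta$ with integral $1$, supported in $\{|x|\le1/n\}$. By Newton's theorem, the logarithmic potential $\mathsf G$ of the Dirac mass minus $\eta$ is supported in the same disc. It satisfies $\nabla\mathsf G\in L^1$ and $\Delta\mathsf G*f=f-\eta*f$. For vector fields this gives
\begin{equation}\label{hodge}
\nabla^\perp\mathsf G*\curl f+\nabla\mathsf G*\Div f=f-\eta*f .
\end{equation}

Fix $J$ with $I$ active. Let $\mathcal M(A)$ consist of the functions $\mathsf f(y,t,\theta_J)$ whose profile $\mathsf f(y,t,\theta)$ is supported over $Q_I(3)$, is $1$-periodic with zero mean in $\theta$, and is of type $(CA,C)$ in $(y,t,\theta)$ at every point. Clearly $\mathcal M(A)\subset O_1(A)$. The zero-mean primitive $\partial_\theta^{-1}$ preserves $\mathcal M(A)$, and
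\[
\nabla\mathcal M(A)\subset\mathcal M(KA),\qquad D_I\mathcal M(A)\subset\mathcal M(K^2A),\qquad v_I\mathcal M(A)\subset\mathcal M(K^{-2}A).
\]
Convolution with a fixed $L^1$ kernel $\mathsf k$ also preserves $\mathcal M(A)$, as long as the support remains in $Q_I(3)$. Indeed, the new profile is $\int\mathsf k(\bar y)\,\mathsf f(y-\bar y,t,\theta-K\bar y_1)\dd\bar y$. Every $f\in\mathcal M(A)$ can be written as $f=K^{-1}(\partial_1f_1-f_2)$, where $f_1,f_2\in\mathcal M(A)$ have profiles $\partial_\theta^{-1}\mathsf f$ and $\partial_{y_1}\partial_\theta^{-1}\mathsf f$. Doing this $4n$ times and moving the derivatives onto $\eta$, we get
\begin{equation}\label{low1}
\eta*f\in\mathcal M(a^4A)\qquad\text{if }f\in\mathcal M(A)\text{ has profile supported over }Q_I(2).
\end{equation}

Start from $\Sigma_J^0=(g_J^2-1)A_J^2\,\mathsf n_J\otimes\mathsf n_J\in\mathcal M(a^2)$. For $0\le j<n$ define
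\begin{align*}
T^j&=-K^{-2}\partial_\theta^{-1}\Sigma_J^j,\qquad W^j=\nabla^\perp\mathsf G*\curl\Div T^j,\qquad\pi^j=\mathsf G*\Div\Div D_IT^j,\\
\Sigma_J^{j+1}&=(\Sigma_J^j+D_IT^j)-\eta*D_IT^j+v_I\otimes W^j+W^j\otimes v_I .
\end{align*}
The tensors $\Sigma_J^j$ are symmetric. By \eqref{hodge} with $f=\Div D_IT^j$,
\[
L_vW^j+\nabla\pi^j+\Div\Sigma_J^j=\Div\Sigma_J^{j+1}.
\]
Each step enlarges the support by at most $1/n$ in $y$, so all profiles are supported over $Q_I(2)$.

Suppose that $\Sigma_J^j\in\mathcal M(A)$. Then $T^j\in\mathcal M(K^{-2}A)$, and since $\nabla\mathsf G\in L^1$ we get $W^j\in\mathcal M(A)$ and $\pi^j\in\mathcal M(KA)$. On profiles $D_I$ acts as $\partial_t+K^2\partial_\theta$, so $\Sigma_J^j+D_IT^j\in\mathcal M(K^{-2}A)$. With \eqref{low1} this shows $\Sigma_J^{j+1}\in\mathcal M(K^{-2}A)$. Hence $W_J=\sum_jW^j$ and $\pi_J=\sum_j\pi^j$ satisfy
\begin{equation}\label{newton}
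\begin{gathered}
L_vW_J+\nabla\pi_J+\Div\Sigma_J^0=\Div\Sigma_J^n,\\
W_J\in\mathcal M(a^2),\qquad\pi_J\in\mathcal M(Ka^2),\qquad\Sigma_J^n\in\mathcal M(a^4).
\end{gathered}
\end{equation}
We set $W=\sum_JW_J=O_1(a^2)$, $\tilde v=v+W$ and $\tilde v_I=v_I+W$.

\step{Step 5: The Nash perturbation.}
The phases must follow $\tilde v$, so we put
\[
\tilde\varphi_J=\sum_{j=0}^\nu\mathcal T_{\tilde v_I}^j(\xi_i\cdot y),\qquad\tilde{\mathsf n}_J=\nabla^\perp\tilde\varphi_J .
\]
On $Q_I(5)$ we have $\tilde v_I=O_1(K^{-2})$, so $\mathcal T_{\tilde v_I}$ and $\tilde v_I\cdot\nabla$ map $O_1(A)$ to $O_1(A/K)$. By telescoping,
\[
(\partial_t+\tilde v\cdot\nabla)\tilde\varphi_J=\tilde v_I\cdot\nabla\mathcal T_{\tilde v_I}^\nu(\xi_i\cdot y),\qquad
\tilde\varphi_J-\varphi_J=\sum_{j+l<\nu}\mathcal T_{\tilde v_I}^j\mathcal T_W\mathcal T_{v_I}^l(\xi_i\cdot y).
\]
Since $\nabla\mathcal T_{v_I}^l(\xi_i\cdot y)=O_0(1)$, we conclude that
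\begin{equation}\label{phase2}
(\partial_t+\tilde v\cdot\nabla)\tilde\varphi_J=O_1(\lambda^{-1}),\qquad\tilde\varphi_J-\varphi_J=O_1(a^2),\qquad\tilde{\mathsf n}_J-\mathsf n_J=O_1(Ka^2).
\end{equation}
In particular $\nabla\tilde\varphi_J=O_1(1)$ and $|\nabla\tilde\varphi_J|\ge\frac12$.

We claim that on $Q_I(5)$
\begin{equation}\label{exp}
\mathrm e^{\mathrm il\lambda\tilde\varphi_J}=O_2(1)\qquad(|l|\le2).
\end{equation}
In a chart with scales $(\ell_2,\tau_2)$, the first derivatives of $\lambda\tilde\varphi_J$ at the origin are $\nabla\tilde\varphi_J$ and $a^{-1}(\partial_t+v\cdot\nabla)\tilde\varphi_J$. The first is bounded, and the second is $\lesssim a^{-1}(\lambda^{-1}+|W|)\lesssim a$. Since $\tilde\varphi_J=O_1(1)$, the derivatives of order $j\ge2$ are at most
\[
C^{1+j}(j!)^2\lambda\Big(\frac{K^2}{a\lambda}\Big)^j\le C^{1+j}(j!)^2\frac{K^4}{a^2\lambda}\le C^{1+j}(j!)^2,
\]
because $n\ge4$. Lemma~\ref{gev}(iii) gives \eqref{exp}.

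Define
\[
\mathsf h_J=-\lambda^{-3}\nabla^\perp\Big(\frac{\sqrt2A_Jg_J}{|\nabla\tilde\varphi_J|^2}\sin\lambda\tilde\varphi_J\Big),\qquad w_J=\Delta\mathsf h_J,\qquad w=\sum_Jw_J,\qquad v'=\tilde v+w .
\]
Each $w_J$, like each $W_J$, is divergence free with zero mean. By the product rule,
\begin{equation}\label{w}
w_J=\sqrt2A_Jg_J\,\tilde{\mathsf n}_J\cos\lambda\tilde\varphi_J+O_1(Ka/\lambda)\cos\lambda\tilde\varphi_J+O_1(Ka/\lambda)\sin\lambda\tilde\varphi_J .
\end{equation}
So $w=O_2(a)$. Using \eqref{disj}, \eqref{amp}, \eqref{phase2} and \eqref{exp}, we obtain
\begin{equation}\label{ww}
w\otimes w=\rho\chi\,\Id-R+\sum_J(\Sigma_J^0+\Omega_J)+E,\qquad E=O_2(Ka^4),
\end{equation}
where
\[
\Omega_J=A_J^2g_J^2\,\tilde{\mathsf n}_J\otimes\tilde{\mathsf n}_J\cos2\lambda\tilde\varphi_J
\]
and $E$ is symmetric and supported in the active cells $Q_I(1)$.

\step{Step 6: The new stress.}
The transport, Nash and oscillation errors of the wave $J$ add up to
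\[
f_J=L_{\tilde v}w_J+\Div\Omega_J=\Div\Upsilon_J,\qquad
\Upsilon_J=D_I(\nabla\mathsf h_J+\nabla\mathsf h_J^{\mathsf T})+\tilde v_I\otimes w_J+w_J\otimes\tilde v_I+\Omega_J .
\]
By \eqref{w} and \eqref{phase2}, $(\partial_t+\tilde v\cdot\nabla)w_J=O_2(K^2a)$. Also $w_J\cdot\nabla\tilde v=O_2(a)$. Since $\tilde{\mathsf n}_J\cdot\nabla\tilde\varphi_J=0$, the divergence of $\Omega_J$ does not differentiate the cosine, and $\Div\Omega_J=O_2(Ka^2)$. Thus
\begin{equation}\label{fJ}
f_J=O_2(K^2a).
\end{equation}

Let $\epsilon=K/\lambda\le a$, $\eta_\epsilon=\epsilon^{-2}\eta(\cdot/\epsilon)$ and $\mathsf G_\epsilon=\mathsf G(\cdot/\epsilon)$. For a vector field $f$ put
\[
\mathcal Rf=\nabla Z+\nabla Z^{\mathsf T}-(\Div Z)\,\Id,\qquad Z=\mathsf G_\epsilon*f .
\]
Then $\Div\mathcal Rf=f-\eta_\epsilon*f$, and so
\begin{equation}\label{anti}
f_J=\Div(\mathcal Rf_J+\eta_\epsilon*\Upsilon_J).
\end{equation}
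Since $\|\nabla\mathsf G_\epsilon\|_{L^1}\lesssim\epsilon$, rule (R3) and \eqref{fJ} give $\mathcal Rf_J=O_2(K^3a/\lambda)\subset O_2(K^3a^4)$.

For the second term of \eqref{anti}, let $\mathsf c=O_1(1)$ be supported in $Q_I(1)$, and let $\mathsf e=\mathrm e^{\mathrm il\lambda\tilde\varphi_J}$ with $l\in\{\pm1,\pm2\}$. Then
\[
\mathsf c\,\mathsf e=\lambda^{-1}\Div(\mathsf c_1\mathsf e)-\lambda^{-1}(\Div\mathsf c_1)\mathsf e,\qquad\mathsf c_1=\frac{\mathsf c\,\nabla\tilde\varphi_J}{\mathrm il|\nabla\tilde\varphi_J|^2}=O_1(1).
\]
After convolution with $\eta_\epsilon$, the first term gains a factor $(\lambda\epsilon)^{-1}=K^{-1}$, with $\eta$ replaced by one of its derivatives. The second gains $K/\lambda\le K^{-1}$. Repeating this $4n$ times and using (R3) and \eqref{exp}, we get
\begin{equation}\label{low2}
\eta_\epsilon*(\mathsf c\,\mathsf e)=O_2(a^4).
\end{equation}
Each entry of $\Upsilon_J$ is a sum of such terms $\mathsf c\,\mathsf e$, with coefficients $O_1(K^2a)\subset O_1(1)$. Therefore $\eta_\epsilon*\Upsilon_J=O_2(a^4)$.

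Now expand
\[
\Eu(v')-\Eu(v)=L_vW+\Div(W\otimes W)+L_{\tilde v}w+\Div(w\otimes w).
\]
By \eqref{newton}, \eqref{ww} and \eqref{anti},
\[
\Eu(v')-\Eu(v)+\nabla\Big(\sum_J\pi_J-\rho\chi\Big)=\Div(R^*-R),
\]
where
\begin{equation}\label{Rstar}
R^*=W\otimes W+E+\sum_J\big(\Sigma_J^n+\mathcal Rf_J+\eta_\epsilon*\Upsilon_J\big)=O_2(K^3a^4).
\end{equation}
Let $R'$ be the trace-free part of the symmetric tensor $R^*$, and let $\pi=\sum_J\pi_J-\rho\chi-\frac12\tr R^*$. This proves (i). All new terms are supported in the active cells $Q_I(3)$, so \eqref{away} and the bounds above give (ii).

\step{Step 7: The estimates at the next stage.}
We have $|v'-v|\lesssim a=\ell_2/\tau_2$, $\ell'=\ell_2/K$ and $\tau'=\tau_2/K^4$. By (R2), the class $O_2$ can be computed in the charts of $v'$. At the scales $(\ell',\tau')$ each derivative then gains a factor $K^{-1}$, which absorbs the constant $C^{|\gamma|}$. Hence
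\begin{equation}\label{convert}
f=O_2(A)\quad\Longrightarrow\quad\|f\|_{v',\ell',\tau'}\lesssim A,
\end{equation}
and this implication holds point by point. From \eqref{Rstar},
\[
\|R'\|_{v',\ell',\tau'}\le CK^3a^4\le\tfrac12K^5a^4=\frac{\delta'}{2K}.
\]
Since $\ell_2,\tau_2\le a$, hypothesis \eqref{hyp} gives $v-v(z)=O_2(a)$ at each point $z$. Also $v'-v=O_2(a)$. Thus
\[
[v']_{v',\ell',\tau'}\le Ca\le Ka=K^{-2}\ell'/\tau' .
\]

We turn to the energy. Since $W_J$ and $w_J$ have zero mean, the trace of \eqref{ww} gives
\[
\av{|v'|^2-|v|^2}=2\rho\av\chi+\av{|W|^2+\tr E}+\sum_J\av{2v_I\cdot W_J+\tr\Sigma_J^0}+\sum_J\av{2\tilde v_I\cdot w_J+\tr\Omega_J}.
\]
The averages do not change if we convolve the terms of the first sum with $\eta$ and those of the second sum with $\eta_\epsilon$. By \eqref{low1} and \eqref{low2}, the convolved terms are $O_2(a^4)$, and their supports have bounded overlap. In view of \eqref{rho},
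\[
G'=\tfrac12\delta'-\av{f}\qquad\text{with }f=O_2(Ka^4).
\]
By (R4) and \eqref{convert}, $\|\av f\|_{\tau'}\le CKa^4\le\delta'/4$. This completes the proof of (iii).

It remains to prove (iv). The output at time $t$ involves only cells with $|t_I-t|\le1$. Their phases involve $v$ and $W$ at times within $1$ of $t_I$, and hence only cells with $|t_{\tilde I}-t_I|\le1$. The cutoffs, amplitudes and shifts of these cells depend only on $F$ and on $(v,R,G)$ at times within $2$ of $t_{\tilde I}$. This proves the first assertion.

For the second, choose an integer $j\in[t_*+1,t_*+2)$. The set $\{d(\cdot,j)\ge10\}$ is non-empty, so there is an active cell $I$ with $t_I=j$. For $J=(I,1)$, replace $\mathsf h_J$ by $-\mathsf h_J$. All identities and estimates in Steps 6 and 7 remain valid, and the output is unchanged for $t\le t_*$. At time $t_I$ we have $A_J\gtrsim a$ on $\{|y|_\infty\le\frac34\}$. This square contains a disc of radius $\gtrsim K^{-1}$ on which $|g_J|\ge\frac12$. Since $|\nabla\tilde\varphi_J|\ge\frac12$ and $\lambda\gg K$, the disc contains a point where $\cos\lambda\tilde\varphi_J=1$. There $|w_J|\gtrsim a$ by \eqref{w}, and the two velocities differ by $2w_J$. This proves Proposition~\ref{iter}.\qed

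\appendix
\section{Gevrey bounds}

We say that $f$ is \emph{of type $(A,C)$} at a point if $|\partial^\gamma f|\le AC^{|\gamma|}(|\gamma|!)^2$ there for all $\gamma$. For vectors and matrices this is understood entrywise. The following facts are classical; we include the proof because the dependence of the constants matters.

\begin{lem}\label{gev}
Let $f$ be of type $(A,C)$ at $z\in\R^p$, with $C\ge1$.
\begin{enumerate}
\item[(i)] If $\tilde f$ is of type $(\tilde A,C)$ at $z$, then $f\tilde f$ is of type $(A\tilde A,2C)$ at $z$.
\item[(ii)] Each $\partial_if$ is of type $(CA,4C)$ at $z$.
\item[(iii)] Let $\Psi$ be a smooth map with $\Psi(z_0)=z$ whose components satisfy $|\partial^\gamma\Psi_i(z_0)|\le\epsilon^{|\gamma|}(|\gamma|!)^2$ for some $\epsilon>0$ and all $\gamma\ne0$. Then $f\circ\Psi$ is of type $(A,2pC\epsilon)$ at $z_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from the Leibniz rule and $i!(j-i)!\le j!$. Part (ii) follows from $j+1\le2^j$. For (iii), let $|\gamma|=j\ge1$. Fa\`a di Bruno's formula expresses $\partial^\gamma(f\circ\Psi)$ as a sum over the partitions of a set of $j$ elements. A partition into $k$ blocks of sizes $j_1,\dots,j_k$ contributes at most
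\[
A(pC)^j\epsilon^j\,(k!\,j_1!\cdots j_k!)^2 .
\]
We have $k!\,j_1!\cdots j_k!\le j!$. The sum of $k!\,j_1!\cdots j_k!$ over all partitions counts the orderings of the set cut into consecutive blocks, and so it equals $2^{j-1}j!$. The claim follows.
\end{proof}

\end{document}
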